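\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Dic}{\mathfrak{D}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The sine law for incoherent dictionaries]{The Wigner--Dyson sine law for Gram matrices of incoherent dictionaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gurevich and Hadani showed that the Gram matrix of $p^{1-\varepsilon}$ random atoms of an incoherent union of orthonormal bases of $\C^p$ obeys the semicircle law. We prove that the agreement with random matrix theory persists down to the spacing between consecutive eigenvalues, provided the dictionary is a complex projective $2$-design. For any number $n$ of atoms with $p^{1-\varepsilon}\le n\le p$, the eigenvalues near each point of the bulk converge to the sine process of the Gaussian unitary ensemble, and the eigenvectors have Gaussian coefficients along the dictionary. These $n\times n$ matrices depend on only $O(n\log n)$ random bits. The result covers the Heisenberg and extended oscillator dictionaries, all complete systems of mutually unbiased bases, and dictionaries of polynomial phases.
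\end{abstract}

\maketitle

\section{Introduction}

A signal of length $p$ is a vector in the Hilbert space $\C^p$. In the examples from finite harmonic analysis, $p$ is prime and the coordinates are indexed by $\mathbb{F}_p$. A \emph{dictionary} is a finite set $\Dic\subset\C^p$ of unit vectors, called \emph{atoms}. It is \emph{$\mu$-coherent} if $|\langle\varphi,\psi\rangle|\le\mu/\sqrt p$ for all distinct atoms $\varphi,\psi$.

For a set $S$ of $n$ atoms, let $\Theta_S$ be the $p\times n$ matrix having these atoms as columns, and let $\mathbf G(S)=\Theta_S^*\Theta_S$ be its Gram matrix. The spectrum of $\mathbf G(S)$ measures how faithfully the dictionary represents coefficient vectors supported on $S$.

\subsection{The spectrum of a random Gram matrix}

The restricted isometry property requires $\mathbf G(S)$ to be near the identity for every $S$, and is very hard to establish for explicit dictionaries (see \cite{BDFKK,KM}). Gurevich and Hadani \cite{GH} considered a random $S$ instead. For a $\mu$-coherent union of orthonormal bases and $n=p^{1-\varepsilon}$, they proved that $\mathbf G(S)$ is near the identity with high probability, and that the eigenvalues of $(p/n)^{1/2}(\mathbf G(S)-I)$ follow the semicircle law. They observed that Wigner's law appears here on a much smaller probability space than usual. Limiting densities have since been found for codes \cite{BT}, Fourier matrices \cite{Fa}, mutually unbiased bases \cite{CX} and other frames \cite{Ku,MMP}; see also the experiments in \cite{HZG}.

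The density is a coarse statistic, which is shared by independent points drawn from it. Random matrices are recognized by the behavior of \emph{neighboring} eigenvalues. For the Gaussian unitary ensemble this behavior is described by the \emph{sine process}, the determinantal point process on $\mathbb R$ with kernel $\sin\pi(u-v)/\pi(u-v)$.

\begin{problem}\label{prb}
Do the eigenvalues of a random Gram matrix, drawn from a \underline{deterministic} dictionary, follow the sine process?
\end{problem}

\subsection{Design dictionaries}

Incoherence alone does not determine the symmetry type of $\mathbf G(S)$. The dictionary may be real. It may also split into orthogonal parts, as the oscillator dictionary of \cite{GH} splits into even and odd signals. A standard condition on fourth moments excludes such symmetries. A probability measure $\nu$ on unit vectors is a (complex projective) \emph{$2$-design} if, for $\psi$ with law $\nu$ and all matrices $M,M'$,
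\begin{equation}\label{design}
\Ex\,(\psi^*M\psi)(\psi^*M'\psi)=\frac{\Tr M\,\Tr M'+\Tr MM'}{p(p+1)} .
\end{equation}

\begin{definition}\label{def}
We call $\Dic$ a $\mu$-coherent \underline{design dictionary} if it lies in a $\mu$-coherent dictionary $\Dic^+$ which carries a $2$-design $\nu$, where $\nu$ is constant on $\Dic$ and $\nu(\Dic)\ge1-1/p$.
\end{definition}

The principal case is $\Dic^+=\Dic$ with the uniform measure. The following examples are verified in Section \ref{examples_sec}:
\begin{itemize}
\item the Heisenberg dictionary $\Dic_H$ and the extended oscillator dictionary $\Dic_{EO}$ of \cite{GH,GHS};
\item any $p+1$ mutually unbiased bases, and any $p^2$ equiangular lines, in $\C^p$;
\item the chirps of \cite{AHSC}, and polynomial phases of any fixed degree $r\ge2$.
\end{itemize}

\subsection{Main results}

Fix $\mu\ge1$, $0<\varepsilon<1$ and $E\in(-2,2)$. Consider any sequence of $\mu$-coherent design dictionaries with $p\to\infty$. Let $p^{1-\varepsilon}\le n\le p$, and let $S\subset\Dic$ be a uniformly random set of $n$ atoms. Put $\theta=(n/p)^{1/2}$ and write the eigenvalues of $\mathbf G(S)$ as
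\[
1+\theta^2+\theta\lambda_i,\qquad i=1,\dots,n .
\]
In this coordinate the Marchenko--Pastur density is
\[
\rho_\theta(x)=\frac{\sqrt{4-x^2}}{2\pi(1+\theta x+\theta^2)},\qquad |x|<2 .
\]
In the regime of \cite{GH} we have $\theta\to0$, and $\rho_0$ is the semicircle.

\subsubsection{The local statistics of the eigenvalues}

Our main result solves Problem \ref{prb} for design dictionaries.

\begin{theorem}[Sine law]\label{sine_thm}
The point process
\[
\sum_{i=1}^n\delta_{\,n\rho_\theta(E)(\lambda_i-E)}
\]
converges in distribution, in the vague topology, to the sine process.
\end{theorem}

There is no averaging over $E$, and the critical regime $n=\alpha p$ is included.

\subsubsection{The statistics of the eigenvectors}

Fix $A>0$. Let $\mathcal V\subset\C^p$ be the spectral subspace of $\Theta_S\Theta_S^*$ which belongs to the eigenvalues with $|\lambda_i-E|\le A/n$. Let $d\omega$ be the uniform probability measure on the unit circle.

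\begin{theorem}[Gaussian eigenvectors]\label{vector_thm}
In probability,
\[
\sup_{w\in\mathcal V,\ \|w\|\le A}\ \Big|\frac1{|\Dic|}\sum_{\varphi\in\Dic}\int e^{\,i\re(\omega\sqrt p\,\langle\varphi,w\rangle)}d\omega-e^{-\|w\|^2/4}\Big|\longrightarrow0 .
\]
\end{theorem}

Thus, for one typical $S$, the coefficients of neighboring eigenvectors along the dictionary are distributed, up to a common phase, as independent complex Gaussians.

\begin{remark}
The sine law is known for Wigner and sample covariance matrices with independent entries \cite{Jo,BP,ESYY,TV}. Bulk universality is also known for graphs of polynomially growing degree \cite{BHKY}. Those proofs use a Gaussian component, or random moves each of which shifts an eigenvalue by a small fraction of the spacing. Here the smallest available move is to change a whole atom, and this shifts eigenvalues by an amount comparable with the spacing. We know of no earlier result on the spacing statistics for any of the dictionaries above.
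\end{remark}

\begin{remark}
Our results concern the bulk of the spectrum for random $S$. We do not treat the spectral edges, and we make no claim about the restricted isometry property for all $S$.
\end{remark}

\subsubsection{The method}

We add the atoms one at a time. Theorem \ref{vector_thm} lets us replace the last $K$ atoms by Gaussian vectors, for any fixed $K$, and $K\to\infty$ Gaussian vectors suffice to create the sine process.

The difficulty lies in Theorem \ref{vector_thm}, since it concerns all moments while (\ref{design}) provides four. We stop the process $s$ steps before the end, where $s$ is a small power of $n$. On a spectral window containing about $s$ eigenvalues, a martingale argument shows that every moment tensor of the dictionary is nearly Gaussian, but only in a weak, Hilbert--Schmidt, sense. Next we show that two independent completions of the process have nearly orthogonal eigenvectors. The Cauchy--Schwarz inequality then shows that a final eigenvector cannot detect the remaining error. This step is the main new idea.

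The supporting tools have earlier sources. Following a resolvent along characteristics is a method of \cite{HL,SW}. Measuring a moment tensor by pairwise inner products goes back to Welch \cite{We}. The treatment of the Gaussian vectors follows the contour integral method of \cite{Jo,Me,GP}. Gaussian eigenvectors were obtained for other models, by other arguments, in \cite{BY,BS}.

\subsubsection{Structure of the paper}

Section \ref{theory_sec} introduces the process and deduces the main results from three statements, of which Theorem \ref{normal_thm} is the central one. That theorem is proved in Section \ref{normal_sec}. Section \ref{examples_sec} treats the examples. Appendix \ref{proofs_sec} contains the remaining proofs.

\section{The local theory of design dictionaries}\label{theory_sec}

\subsection{Terminology}

The letters $c,C$ denote positive constants which may depend on $\mu,\varepsilon,E$ and on other parameters declared to be fixed, but not on $p$. The same holds for the constants in $O(\cdot)$ and $\asymp$. We always take $p$ large. The upper half-plane is $\C_+$, and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. For a matrix $R$ we put $\im R=(R-R^*)/2i$.

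\subsection{Basic set-up}

\subsubsection{Sampling}

Taking $M=M'=\varphi\varphi^*$ in (\ref{design}) gives the first of the bounds
\begin{equation}\label{weights}
\nu(\{\varphi\})\le2/p^2,\qquad |\Dic^+|\le p^C .
\end{equation}
The second follows from a theorem of Alon \cite{Al}: a real $N\times N$ matrix with unit diagonal, whose other entries are at most $\alpha$ in modulus, $N^{-1/2}\le\alpha<1/4$, has rank at least $c\log N/(\alpha^2\log(1/\alpha))$. We apply it to the real part of the Gram matrix of $\Dic^+$, which has rank at most $2p$.

\textbf{Convention:} From now on, except in Section \ref{examples_sec}, all atoms are multiplied by $\theta^{-1}$.

Let $a,a',a_1,\dots,a_n$ be independent rescaled atoms drawn from $\nu$. Let $g$ be a complex Gaussian vector with covariance $I/n$. The symbols $\Ex_a,\Ex_g$ indicate averages over these variables alone. By (\ref{design}),
\begin{equation}\label{design2}
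\Ex_a\,(a^*Ma)(a^*M'a)=\frac p{p+1}\cdot\frac{\Tr M\,\Tr M'+\Tr MM'}{n^2},
\end{equation}
and consequently
\begin{equation}\label{variance}
\Ex_a\,a^*Ma=n^{-1}\Tr M,\qquad \Ex_a|a^*Ma-n^{-1}\Tr M|^2\le n^{-2}\|M\|_{HS}^2 .
\end{equation}
The relations (\ref{variance}) also hold for $g$.

Let $\mathcal F_t$ be the $\sigma$-algebra generated by $a_1,\dots,a_t$. Let $\mathcal A_t$ be the event that these atoms are distinct and belong to $\Dic$. By (\ref{weights}), $\Pr(\mathcal A_{t+1}\mid\mathcal F_t)\ge1-3/p$ on $\mathcal A_t$, so $\Pr(\mathcal A_n)\ge c$. Conditionally on $\mathcal A_n$, the sample is a uniformly random subset of $\Dic$.

\subsubsection{Resolvents}

For $z\in\C_+$ put
\begin{gather*}
H_t=\theta\sum_{j\le t}a_ja_j^*-(\theta+\theta^{-1})I,\qquad R_t(z)=(H_t-z)^{-1},\\
m_t(z)=\theta^{-1}+n^{-1}\Tr R_t(z),\qquad D_t(u,z)=\theta^{-1}+u^*R_t(z)u .
\end{gather*}
The spectrum of $H_n$ consists of $\lambda_1,\dots,\lambda_n$ and $p-n$ copies of $-\theta-\theta^{-1}\le-2$. We have $\Ex_aD_t(a,z)=m_t(z)$, and
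\begin{equation}\label{rankone}
R_{t+1}(z)=R_t(z)-\frac{R_t(z)a_{t+1}a_{t+1}^*R_t(z)}{D_t(a_{t+1},z)} .
\end{equation}

\subsubsection{Characteristics}

Write $E=2\cos\phi$ with $0<\phi<\pi$. For real $L\in[n,5n]$ put
\[
\zeta_L=(L/n)^{1/2}e^{i\phi},\qquad d_L=\frac{\zeta_L}{1+\theta\zeta_L},\qquad z_{t,L}=\zeta_L-\theta+\frac t{n\,d_L}.
\]
The point $z_{t,L}$ moves along a line and reaches the real axis at time $L$. Throughout, $\sigma=L-t$ denotes the remaining time. Direct computation gives $|d_L|\asymp\im d_L\asymp1$ and
\begin{gather}
n\im z_{t,L}=(n/L)^{1/2}\sigma\sin\phi,\qquad z_{n,n}=E,\qquad \im d_n=|d_n|^2\sin\phi=\pi\rho_\theta(E),\label{char1}\\
|z_{t,L}-z_{t,L'}|\asymp|L-L'|/n,\qquad |d_L-d_{L'}|\le C|L-L'|/n .\label{char2}
\end{gather}
Moreover $R_0(z_{0,L})=-\theta(1+\theta\zeta_L)^{-1}I$. Hence, for distinct atoms $u,v$,
\begin{equation}\label{initial}
m_0(z_{0,L})=D_0(u,z_{0,L})=d_L,\qquad |u^*R_0(z_{0,L})v|\le Cn^{-1/2}.
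\end{equation}

\subsection{Three statements}

The first statement controls the density of eigenvalues on every scale much larger than the spacing.

\begin{proposition}[Local law]\label{local_prop}
If $0\le t\le n\le L\le3n$ and $\sigma=L-t\ge1$, then
\[
\Pr\big(|m_t(z_{t,L})-d_L|>\sigma^{-2/5}\big)\le C\exp(-c\sigma^{1/10}).
\]
\end{proposition}

The proof is in Appendix \ref{proofs_sec}.

\begin{theorem}[Normality]\label{normal_thm}
Fix $A>0$ and an integer $K\ge0$, and put $T=n-K$. Let $\Pi$ be the spectral projection of $H_T$ on $[E-A/n,E+A/n]$. Conditionally on $\mathcal A_T$, in probability,
\[
\sup_{w=\Pi w,\ \|w\|\le A}\Big|\,\Ex_a\int e^{\,i\re(\omega\sqrt n\,w^*a)}d\omega-e^{-\|w\|^2/4}\Big|\longrightarrow0 .
\]
\end{theorem}

The proof occupies Section \ref{normal_sec}. The case $K=0$ gives Theorem \ref{vector_thm}, because $\nu$ is within $1/p$, in total variation, of the uniform measure on $\Dic$.

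\begin{proposition}[Gaussian steps]\label{gauss_prop}
For a sequence of integers $K\to\infty$, let $p\ge K$, $\beta>0$ and $x_1,\dots,x_p\in\mathbb R$ be given, and put $f(\xi)=\beta+\sum_j(x_j-\xi)^{-1}$. Suppose that $f(K\xi)$ tends to a constant $d\in\C_+$, locally uniformly in $\xi\in\C_+$. Let $\Gamma$ be a $p\times K$ matrix of independent standard complex Gaussians. Then the eigenvalues of $\operatorname{diag}(x_j)+\beta^{-1}\Gamma\Gamma^*$, multiplied by $\pi^{-1}\im d$, converge in distribution to the sine process.
\end{proposition}

The proof is in Appendix \ref{proofs_sec}.

\subsection{Proof of Theorem \ref{sine_thm}}

We use two standard facts about holomorphic functions on $\C_+$ with nonnegative imaginary part. A family of such functions, scalar or matrix valued, which is bounded at one point is precompact for locally uniform convergence. Also, locally uniform convergence implies vague convergence of the representing measures.

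Passing to a subsequence, assume that $\theta$ converges, so that $d_n\to d\in\C_+$. Condition on $\mathcal A_{n-K}$. Let $w_j$ be an orthonormal eigenbasis of $H_{n-K}$, with eigenvalues $E+x_j/n$. Put $\beta=\theta^{-1}$ and
\[
f_p(\xi)=m_{n-K}(E+\xi/n)=\beta+\sum_j\frac1{x_j-\xi}.
\]
For $0\le h\le n$ let
\[
\xi_h=n(z_{n-K,n+h}-E)=-K/d_n+ih\sin\phi+O((K+h)^2/n).
\]
Since $\Pr(\mathcal A_{n-K})\ge c$, Proposition \ref{local_prop} gives, with constants independent of $K$ and $h$,
\begin{equation}\label{micro}
\Pr\big(|f_p(\xi_h)-d_{n+h}|>(K+h)^{-2/5}\big)\le C\exp(-c(K+h)^{1/10}).
\end{equation}

\textbf{Step 1: replacing $K$ atoms.} Fix $K\ge1$. Let $c_1,\dots,c_K$ be either the last $K$ atoms multiplied by independent uniform phases, or independent copies of $g$. Put $\widetilde H=H_{n-K}+\theta\sum_ic_ic_i^*$. In the first case $\widetilde H=H_n$, and conditioning further on $\mathcal A_n$ changes its law by $O(K/p)$ in total variation. We show that the spectra of $n(\widetilde H-E)$ have the same subsequential limits in the two cases.

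Put $\gamma_j=\sqrt n\,(c_i^*w_j)_{i\le K}\in\C^K$ and
\[
\mathcal D_p(\xi)=\beta I+\sum_j\frac{\gamma_j\gamma_j^*}{x_j-\xi}=f_p(\xi)I+\sum_j\frac{\gamma_j\gamma_j^*-I}{x_j-\xi}.
\]
The ratio of the characteristic polynomials of $n(\widetilde H-E)$ and $n(H_{n-K}-E)$ is $\beta^{-K}\det\mathcal D_p$. Hence the spectrum of $n(\widetilde H-E)$ is the representing measure of
\begin{equation}\label{newf}
f_p-(\det\mathcal D_p)'/\det\mathcal D_p .
\end{equation}
By (\ref{variance}) and independence, for every set $J$ of indices determined by $H_{n-K}$,
\begin{equation}\label{far}
\Ex\Big[\Big\|\sum_{j\in J}\frac{\gamma_j\gamma_j^*-I}{x_j-\xi}\Big\|_{HS}^2\ \Big|\ \mathcal F_{n-K}\Big]\le K^2\sum_{j\in J}\frac1{|x_j-\xi|^2}\le K^2\,\frac{\im f_p(\xi)}{\im\xi}.
\end{equation}
By (\ref{micro}) and (\ref{far}), the pairs $(f_p,\mathcal D_p)$ are tight. Take a subsequence along which $f_p$ converges in distribution to some $f$. The points $x_j$ then converge, jointly with $f_p$, to the poles of $f$.

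The number of $j$ with $|x_j|\le A$ is tight. By Theorem \ref{normal_thm} and L\'evy's continuity theorem, the conditional law of the corresponding $\gamma_j$ is asymptotically that of independent standard Gaussian vectors. For $J=\{j:|x_j|>A\}$, fixed $\xi$ and large $A$, the middle expression in (\ref{far}) is at most $CA^{-1}\im f_p(\xi_A)$. By (\ref{micro}), this is negligible when $p\to\infty$ and then $A\to\infty$. Therefore, in both cases, $(f_p,\mathcal D_p)$ converges in distribution to $(f,\mathcal D)$, where
\[
\mathcal D(\xi)=f(\xi)I+\sum_j\frac{\gamma_j\gamma_j^*-I}{x_j-\xi},
\]
the $x_j$ are now the poles of $f$, counted with their masses, and the $\gamma_j$ are independent standard Gaussian vectors.

The function $\det\mathcal D$ is almost surely not identically zero. Indeed, by (\ref{micro}) and (\ref{far}), $\mathcal D(-K/d+ih\sin\phi)\to dI$ in probability as $h\to\infty$. Since $\det\mathcal D_p$ has no zeros in $\C_+$, Hurwitz's theorem shows that $\det\mathcal D$ has none either. So (\ref{newf}) has the same limit in the two cases.

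\textbf{Step 2: letting $K$ grow.} By Step 1 and a diagonal argument, there is a sequence $K=K(p)\to\infty$, $K\le\log n$, along which the distance between the laws of the two spectra tends to zero. Apply (\ref{micro}) with $h=rK$ for rational $r\in[0,1]$. It shows that $f_p(K\xi)\to d$ in probability at points $\xi=-1/d+ir\sin\phi+o(1)$. By precompactness and the identity theorem, the convergence in probability holds locally uniformly on $\C_+$. Proposition \ref{gauss_prop}, applied conditionally on $H_{n-K}$, gives the sine process in the Gaussian case. The scaling factor is correct by (\ref{char1}). The theorem is proved.

\section{Proof of Theorem \ref{normal_thm}}\label{normal_sec}

Fix an integer $k\ge2$, which bounds the order of the moments considered. Put
\[
s=\lfloor n^{1/(10k)}\rfloor,\qquad b=\lceil n^{1/(10^4k^2)}\rceil,\qquad t_0=n-s .
\]

\subsection{Preliminaries on resolvents}

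\subsubsection{Derivatives}\label{deriv_sub}

For $\eta=\im z$ we have the identity
\begin{equation}\label{ward}
\|R_t(z)x\|^2=\|R_t(z)^*x\|^2=\eta^{-1}\im x^*R_t(z)x .
\end{equation}
Let $F=x^*R_ty$ and $B=(\im x^*R_t(z)x\cdot\im y^*R_t(z)y)^{1/2}$, or else let $F=m_t$ and $B=\im m_t(z)$. If $|z'-z|\le\eta/2$, then $|\lambda-z'|\asymp|\lambda-z|$ for real $\lambda$. Therefore
\begin{equation}\label{deriv}
|F'(z')|\le CB/\eta,\qquad |F''(z')|\le CB/\eta^2 .
\end{equation}
In particular, for large $\sigma$, moving from $z_{t,L}$ to $z_{t+1,L}$ changes $F$ by $O(B/\sigma)$.

The bound on $F'$ improves when $F$ is nearly constant. Let $0<\alpha<1$, let $B\le C$ at $z=z_{t,L}$, and let $|L'-L|=\lceil\sigma^{1-\alpha/2}\rceil$. Suppose that $|F(z_{t,L'})-F(z_{t,L})|\le C\sigma^{-\alpha}+|d_{L'}-d_L|$. Then Taylor's formula, (\ref{char2}) and (\ref{deriv}) give
\begin{equation}\label{deriv2}
|F'|\le C+Cn\sigma^{-1-\alpha/2}\quad\text{at $z_{t,L}$ and at $z_{t+1,L}$}.
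\end{equation}

\subsubsection{Regular times}

An atom is \emph{unused} at time $t$ if it is not one of $a_1,\dots,a_t$. An integer $L\in[n,2n]$ is \emph{admissible} at time $t$ if $\sigma=L-t\ge b$.

\begin{definition}
A time $t\le n$ is \underline{regular} if $a_1,\dots,a_t$ are distinct and, for every admissible $L$:
\begin{enumerate}
\item[(R1)] $|m_t(z_{t,L})-d_L|\le\sigma^{-2/5}$;
\item[(R2)] $|D_t(u,z_{t,L})-d_L|\le\sigma^{-1/3}$ and $|u^*R_t(z_{t,L})v|\le\sigma^{-1/3}$ for all distinct unused atoms $u,v$;
\item[(R3)] $|D_t(a_j,z_{t+1,L})|\le5\theta^{-2}$ for all $j\le t$.
\end{enumerate}
We denote by $\Reg_t\in\mathcal F_t$ the event that all the times $0,\dots,t$ are regular.
\end{definition}

\begin{proposition}\label{regular_prop}
For every $t\le n$, the probability that $a_1,\dots,a_t$ are distinct and $\Reg_t$ fails is at most $n^{-10}$.
\end{proposition}

The proof is in Appendix \ref{proofs_sec}.

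\subsubsection{One step of the process}\label{step_sub}

Suppose that (R1) and (R2) hold at a time $t<n$, and let $L$ be admissible. Let $U$ be the set of unused atoms, possibly with one or two atoms removed. For vectors $x,y$, define $B$ as above at $z=z_{t,L}$, and put
\begin{gather*}
X_t=x^*R_t(z_{t,L})y,\qquad R=R_t(z_{t+1,L}),\qquad D=D_t(a,z_{t+1,L}),\\
Y=(x^*Ra)(a^*Ry),\qquad \delta_t(a)=x^*Ry-X_t-\one_U(a)\,Y/D .
\end{gather*}
By (\ref{rankone}), $X_{t+1}-X_t=\delta_t(a_{t+1})$ whenever $a_{t+1}\in U$.

\begin{lemma}\label{step_lemma}
We have
\[
|\Ex_a\delta_t|\le CB\sigma^{-7/5},\qquad \Ex_a|\delta_t|^2\le CB^2\sigma^{-2},\qquad |\delta_t|\le CB/\sigma+C\max_{a\in U}|Y| .
\]
\end{lemma}

\begin{proof}
We have $\Ex_aY=n^{-1}x^*R^2y$ and $z_{t+1,L}-z_{t,L}=1/(nd_L)$. So (\ref{deriv}) gives
\begin{equation}\label{step}
\delta_t=d_L^{-1}\Ex_aY-\one_U\,Y/D+O(B\sigma^{-2}).
\end{equation}
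By (\ref{design2}) and (\ref{ward}), $\Ex_a|Y|^2\le CB^2\sigma^{-2}$. By (R2), $D=d_L+O(\sigma^{-1/3})$ on $U$. This gives the last two bounds. By (\ref{weights}), (\ref{variance}) and (R1),
\[
\Ex_a\big|d_L^{-1}-\one_U/D\big|^2\le C\nu(U^c)+C\Ex_a|D-d_L|^2\le C(n^{-1}+\sigma^{-1}+\sigma^{-4/5}).
\]
The first bound now follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Fundamental estimates}

The following objects are determined at time $t_0$. Let $U_0$ be the set of unused atoms. Let $P$ be the spectral projection of $H_{t_0}$ on $\{|\lambda-E|\le b^2s/n\}$, and let $W=\im R_{t_0}(z_{t_0,n})$. The matrix $W$ is positive definite and commutes with $P$. Since $\im z_{t_0,n}\asymp|z_{t_0,n}-E|\asymp s/n$,
\begin{equation}\label{Winv}
\|W^{-1}P\|\le Cb^4s/n .
\end{equation}
We compare the moments of the dictionary with Gaussian moments through
\[
\Delta_\ell=\Ex_a\,\one_{U_0}(a)\big(W^{1/2}aa^*W^{1/2}\big)^{\otimes\ell}-\Ex_g\big(W^{1/2}gg^*W^{1/2}\big)^{\otimes\ell}.
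\]

\begin{theorem}[Fundamental estimates]\label{estimates_thm}
For $1\le\ell\le k$ and every $x\in\C^p$,
\begin{align}
\Ex\big[\one_{\Reg_{t_0}}\|\Delta_\ell\|_{HS}^2\big]&\le Cs^{-\ell-1/15},\label{est1}\\
\Ex\big[\one_{\Reg_T}(x^*\Pi x)^\ell\mid\mathcal F_{t_0}\big]&\le C\,(b\|x\|^2/s)^\ell,\label{est2}\\
\Ex\big[\one_{\Reg_T}\Tr\,(I-P)\Pi\big]&\le C/b .\label{est3}
\end{align}
\end{theorem}

The proof is in Subsection \ref{estimates_sub}.

\subsection{Deduction of Theorem \ref{normal_thm}}

For each outcome of $a_1,\dots,a_T$, choose a vector $w$ which attains the supremum in the theorem. Put $y=W^{-1/2}Pw$ and
\[
e_\ell=n^\ell\,\Ex_a\one_{U_0}(a)|(Pw)^*a|^{2\ell}-\ell!\,\|Pw\|^{2\ell}=n^\ell\,\Tr\big(\Delta_\ell\,(yy^*)^{\otimes\ell}\big).
\]
Let $\varsigma=\one_{\Reg_T}\operatorname{sign}e_\ell$. Since $\Delta_\ell$ is $\mathcal F_{t_0}$-measurable,
\[
\Ex\big[\one_{\Reg_T}|e_\ell|\mid\mathcal F_{t_0}\big]\le n^\ell\,\one_{\Reg_{t_0}}\|\Delta_\ell\|_{HS}\ \big\|\Ex[\varsigma\,(yy^*)^{\otimes\ell}\mid\mathcal F_{t_0}]\big\|_{HS}.
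\]
Run a second, independent, continuation of the process from time $t_0$, and denote its variables by $w',y',\varsigma'$. The square of the last norm equals
\[
\Ex\big[\varsigma\varsigma'\,|y^*y'|^{2\ell}\mid\mathcal F_{t_0}\big].
\]
Now $y^*y'=w^*x$, where $x=W^{-1}Pw'$ is conditionally independent of the first continuation. Also $|w^*x|^2\le A^2x^*\Pi x$. By (\ref{Winv}) and (\ref{est2}), the square of the norm is at most $C(b^9s/n^2)^\ell$. Together with (\ref{est1}), this gives
\begin{equation}\label{moments}
\Ex\big[\one_{\Reg_T}|e_\ell|\big]\le C\,b^{9\ell/2}s^{-1/30}\longrightarrow0,\qquad 1\le\ell\le k .
\end{equation}

By Proposition \ref{regular_prop}, $\Pr(\Reg_T\mid\mathcal A_T)\to1$. We also have $\nu(U_0^c)\le C/n$ and
\[
n\,\Ex_a|(w-Pw)^*a|^2=\|w-Pw\|^2\le A^2\Tr\,(I-P)\Pi .
\]
By (\ref{est3}), we may therefore replace $\omega\sqrt n\,w^*a$ by $Z=\omega\sqrt n\,\one_{U_0}(a)(Pw)^*a$, and $\|w\|$ by $\|Pw\|$, with an error tending to zero in probability. The law of $Z$ is rotation invariant. So, by (\ref{moments}), the first $2k$ moments of $\re Z$ agree asymptotically with those of a centered Gaussian of variance $\|Pw\|^2/2$. By Taylor's formula, the supremum in the theorem is at most
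\[
2A^{2k}k!/(2k)!
\]
plus a term tending to zero in probability. As $k$ is arbitrary, Theorem \ref{normal_thm} follows.

\subsection{Proof of Theorem \ref{estimates_thm}}\label{estimates_sub}

\subsubsection{Proof of (\ref{est1})}

Here $L=n$, $d=d_n$ and $\kappa=|d|^2/2$. Put $t_1=n-s^2$. We consider times $t_1\le t\le t_0$, so that $s\le\sigma\le s^2\le n^{1/5}$. At a regular time, (\ref{deriv2}) with $\alpha=1/3$ gives
\begin{equation}\label{small}
|u^*R_t(z)^2v|+|m_t'(z)|\le Cn\sigma^{-7/6},\qquad z\in\{z_{t,n},z_{t+1,n}\},
\end{equation}
for all unused $u,v$, equal or not.

Expanding the square,
\begin{multline}\label{potential}
\|\Delta_\ell\|_{HS}^2=\Ex_{a,a'}\one_{U_0}(a)\one_{U_0}(a')|a^*Wa'|^{2\ell}\\
-2\,\ell!\,\Ex_a\one_{U_0}(a)\Big(\frac{a^*W^2a}n\Big)^\ell+\ell!\,\Ex_g\Big(\frac{g^*W^2g}n\Big)^\ell .
\end{multline}
For a resolvent $R$ we have $(\im R)^2=\frac12RR^*-\frac14(R^2+R^{*2})$. So on $\Reg_{t_0}$, by (\ref{char1}), (\ref{ward}) and (\ref{small}), both $a^*W^2a/n$ for $a\in U_0$ and $n^{-2}\Tr W^2$ equal $(\kappa/s)(1+O(s^{-1/6}))$. As $\|W\|\le Cn/s$, the Gaussian form $g^*W^2g/n$ differs from its mean by $O(s^{-3/2})$ in every fixed $L^q$ norm. Thus the last two terms of (\ref{potential}) add up to
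\[
-s^{-\ell}\big(\ell!\,\kappa^\ell+O(s^{-1/6})\big).
\]
The case $a=a'$ contributes $O(p^{-2})$ to the first term. By (\ref{weights}) and Proposition \ref{regular_prop}, $\Pr(\Reg_{t_1})-\Pr(\Reg_{t_0})\le Cs^2/n$. It therefore suffices to prove, for fixed atoms $u\ne v$, that
\begin{equation}\label{clt}
\Ex\big[\one_{\Reg_{t_0}}\one_{\{u,v\in U_0\}}\,s^\ell|u^*Wv|^{2\ell}\big]\le\Pr(\Reg_{t_1})\,\ell!\,\kappa^\ell+Cs^{-1/15}.
\end{equation}

We follow $Z_t=u^*(\im R_t(z_{t,n}))v$ from $t_1$ to $t_0$. Suppose that $\Reg_t$ holds and that $u,v$ are unused. Use the notation of \ref{step_sub} with $(x,y)=(u,v)$, removing $u$ and $v$ from $U$. Let $\delta_t'$ be the analogue of $\delta_t$ for the pair $(v,u)$, and put $\Xi_t=(\delta_t-\overline{\delta_t'})/2i$. If $\Reg_t$ fails or one of $u,v$ has been used, put $\Xi_t=0$. On the event in (\ref{clt}),
\begin{equation}\label{sum}
u^*Wv=Z_{t_1}+\sum_{t_1\le t<t_0}\Xi_t(a_{t+1}),\qquad |Z_{t_1}|\le s^{-2/3}.
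\end{equation}
By (R2) and Lemma \ref{step_lemma}, $|\Xi_t|\le C\sigma^{-2/3}$.

\textbf{The mean of a step.} Write
\[
d^{-1}-\one_U/D=d^{-2}(D-d)+r .
\]
On $U$ we have $r=O(\sigma^{-2/3})$. Off $U$ we have $r=O(\theta^{-2})$, by (R3) for used atoms and by (R2) for $u,v$. Since $\nu(U^c)\le Cn/p^2=C\theta^4/n$, it follows that $\Ex_a|r|^2\le C\sigma^{-4/3}$. So $|\Ex_aYr|\le C\sigma^{-5/3}$. Next, (\ref{design2}) gives
\[
\Ex_aY(D-d)=(m_t(z_{t+1,n})-d)\,\Ex_aY+\frac p{p+1}\,\frac{u^*R^3v}{n^2}-\frac{\Tr R}{(p+1)n}\,\Ex_aY .
\]
Here $|\Ex_aY|\le C\sigma^{-7/6}$ by (\ref{small}), $|u^*R^3v|\le Cn^2\sigma^{-2}$ by (\ref{deriv}), and $|\Tr R|\le Cn/\theta$ by (R1). The first term is thus $O(\sigma^{-2/5-7/6})$ and the other two are $O(\sigma^{-2})$. By (\ref{step}), and the same argument for $\delta_t'$,
\begin{equation}\label{drift}
|\Ex_a\Xi_t|\le C\sigma^{-47/30}.
\end{equation}

\textbf{The covariance of a step.} Put
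\[
Q=\frac1{2i}\big(d^{-1}Rvu^*R-\bar d^{\,-1}R^*vu^*R^*\big).
\]
By (\ref{step}), $\Xi_t$ differs from $-\one_U\,a^*Qa$ by $O(\sigma^{-7/6})$ in $L^2(\nu)$. By (\ref{char1}), (\ref{ward}) and (R2), both $\|Ru\|^2$ and $\|Rv\|^2$ equal $n|d|^2\sigma^{-1}(1+O(\sigma^{-1/3}))$. The quantities
\[
u^*R^2u,\quad v^*R^2v,\quad u^*R^2v,\quad v^*R^2u,\quad u^*RR^*v
\]
are all $O(n\sigma^{-7/6})$. For the first four this is (\ref{small}); for the last, use (R2) and $RR^*=\im R/\im z_{t+1,n}$. Hence
\[
n^{-2}\Tr QQ^*=\kappa\sigma^{-2}+O(\sigma^{-7/3}),\qquad n^{-2}\big(|\Tr Q^2|+|\Tr Q|^2\big)=O(\sigma^{-7/3}).
\]
Dropping $\one_U$ can only increase a second moment. So (\ref{design2}) gives, for all $|\omega|=1$,
\begin{equation}\label{cov}
\Ex_a(\re\omega\Xi_t)^2\le\tfrac12\kappa\sigma^{-2}(1+Cs^{-1/6}).
\end{equation}

\textbf{Conclusion.} Condition on $\mathcal F_{t_1}$, and consider the martingale
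\[
\mathcal Z_t=\sqrt s\sum_{t_1\le j<t}\big(\Xi_j(a_{j+1})-\Ex_a\Xi_j\big).
\]
Its increments are $O(s^{-1/6})$. By (\ref{cov}), the conditional covariance of an increment, viewed as a vector in $\mathbb R^2$, is at most $\frac12v_tI$, where the numbers $v_t$ are deterministic and $\sum v_t\le\kappa+Cs^{-1/6}$. The function $|z|^{2\ell}$ is convex, with Laplacian $4\ell^2|z|^{2\ell-2}$. Taylor's formula therefore gives
\[
\Ex|\mathcal Z_{t+1}|^{2\ell}\le\Ex|\mathcal Z_t|^{2\ell}+\ell^2v_t\,\Ex|\mathcal Z_t|^{2\ell-2}+Cs^{-1/6}v_t\big(1+\Ex|\mathcal Z_t|^{2\ell-2}\big).
\]
By induction on $\ell$, we get $\Ex|\mathcal Z_t|^{2\ell}\le\ell!\,(\sum_{j<t}v_j)^\ell+Cs^{-1/6}$. Finally, on the event in (\ref{clt}), which is contained in $\Reg_{t_1}$, formulas (\ref{sum}) and (\ref{drift}) give
\[
\sqrt s\,u^*Wv=\mathcal Z_{t_0}+O(s^{-1/15}).
\]
This proves (\ref{clt}), and with it (\ref{est1}).

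\subsubsection{Proof of (\ref{est2})}

Condition on $\mathcal F_{t_0}$ and let $\|x\|=1$. For $t_0\le t\le T$ and integers $L\in[n+b,n+s]$, put $X_t^L=x^*R_t(z_{t,L})x$. Let
\[
\mathcal N=n/s+\max_{t,L}\big\|\one_{\Reg_t}X_t^L\big\|_k ,
\]
where $\|\cdot\|_k$ is the conditional $L^k$ norm. This number is finite. We claim that $\mathcal N\le Cn/s$.

Apply Lemma \ref{step_lemma} with $y=x$ and with $U$ the set of all unused atoms. To bound $Y$, write $R^L=R_t(z_{t+1,L})$, so that
\[
R^L=R^{n+s}+\sum_{L\le L'<n+s}(z_{t+1,L'}-z_{t+1,L'+1})R^{L'}R^{L'+1}.
\]
On $\Reg_t$, for $a\in U$, this identity with (\ref{ward}) and (R2) yields
\[
|x^*R^La|+|a^*R^Lx|\le C(n/s)^{1/2}+C\sum_{L\le L'<n+s}\frac{|X_t^{L'}|^{1/2}}{L'-t}.
\]
Set $\delta_t=0$ off $\Reg_t$. Then $|\delta_t|\le B_t$, where $B_t$ is $\mathcal F_t$-measurable and $\|B_t\|_k\le C\mathcal N\log^2n$. By Lemma \ref{step_lemma} and H\"older's inequality,
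\[
\|\Ex_a\delta_t\|_k\le\frac{C\mathcal N}{\sigma^{7/5}},\qquad \big\|\Ex_a|\delta_t|^2\big\|_{k/2}\le\frac{C\mathcal N^2}{\sigma^2},\qquad \Ex|\delta_t(a_{t+1})|^k\le\frac{C(\mathcal N\log^2n)^k}{\sigma^2}.
\]
The Burkholder--Rosenthal inequality \cite{Bu} states that martingale differences $\epsilon_j$ satisfy
\[
\Big\|\sum\epsilon_j\Big\|_k\le C_k\Big\|\sum\Ex[|\epsilon_j|^2\mid\mathcal F_{j-1}]\Big\|_{k/2}^{1/2}+C_k\Big(\sum\Ex|\epsilon_j|^k\Big)^{1/k}.
\]
On $\Reg_t$ we have $X_t^L=X_{t_0}^L+\sum_{t_0\le j<t}\delta_j(a_{j+1})$, and $|X_{t_0}^L|\le1/\im z_{t_0,L}\le Cn/s$. Summing over $\sigma\ge b$, we obtain
\[
\mathcal N\le Cn/s+C\mathcal N\big(b^{-2/5}+b^{-1/k}\log^2n\big).
\]
The last term is $o(\mathcal N)$, so the claim holds.

Since $\im z_{T,n+b}\asymp|z_{T,n+b}-E|\asymp b/n$, we have the operator inequality
\begin{equation}\label{Pi}
\Pi\le C\,\frac bn\,\im R_T(z_{T,n+b}).
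\end{equation}
The claim and (\ref{Pi}) give (\ref{est2}).

\subsubsection{Proof of (\ref{est3})}

Keep the preceding notation, with $L=n+b$. On $\Reg_t$, the quantity $X_t^L+\delta_t(a_{t+1})$ equals $X_{t+1}^L$ if $a_{t+1}\in U$, and equals $x^*R^Lx$ otherwise. In both cases its imaginary part is nonnegative. Lemma \ref{step_lemma}, in which now $B=\im X_t^L$, gives
\[
\Ex\big[\one_{\Reg_{t+1}}\im X_{t+1}^L\mid\mathcal F_t\big]\le(1+C\sigma^{-7/5})\,\one_{\Reg_t}\im X_t^L .
\]
The product of these factors is bounded. Sum over $x$ in an orthonormal basis of $\ker P$ and use (\ref{Pi}):
\[
\Ex\big[\one_{\Reg_T}\Tr\,(I-P)\Pi\mid\mathcal F_{t_0}\big]\le C\,\frac bn\,\one_{\Reg_{t_0}}\Tr\,(I-P)\im R_{t_0}(z_{t_0,n+b}).
\]
For $|\lambda-E|>b^2s/n$ we have
\[
\im\frac1{\lambda-z_{t_0,n+b}}\le\frac{Cs/n}{|\lambda-E|^2}\le\frac C{b^2}\,\im\frac1{\lambda-z_{t_0,n+b^2s}}.
\]
By (R1), the last trace is therefore at most $Cn/b^2$. This proves (\ref{est3}).

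\section{Examples of design dictionaries}\label{examples_sec}

In this section atoms are unit vectors.

\subsection{The Heisenberg and extended oscillator dictionaries}

Let $p>3$ be prime. The time-frequency shifts $\pi(v)$, $v\in\mathbb F_p^2$, together with the Weil representation of $SL_2(\mathbb F_p)$, define the Heisenberg--Weil representation of the Jacobi group $J$ on $\C^p$. The dictionary $\Dic_H$ is the union of the eigenbases attached to the lines in $\mathbb F_p^2$. The dictionary $\Dic_{EO}$ is the union of the eigenbases attached to the non-split maximal tori of $J$. They are $1$-coherent and $4$-coherent respectively \cite{GH,GHS}. In both cases $J$ permutes the atoms up to scalars, so the following well-known fact applies.

\begin{lemma}
If $J$ permutes the atoms of a dictionary up to scalars, then the uniform measure on the dictionary is a $2$-design.
\end{lemma}

\begin{proof}
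The linear map $\mathcal T(M)=\Ex\,(\psi^*M\psi)\psi\psi^*$ commutes with conjugation by $J$. The matrices $\pi(v)$ form a basis of eigenvectors for conjugation by the time-frequency shifts, with distinct characters. The group $SL_2(\mathbb F_p)$ permutes those with $v\ne0$ transitively. So $\mathcal T$ acts by a scalar on $I$, necessarily $1/p$, and by a single scalar on the traceless matrices. Since $\mathcal T$ has trace $1$, the second scalar is $1/(p(p+1))$. This is (\ref{design}).
\end{proof}

\subsection{Unbiased bases and equiangular lines}

In any dimension $p$, a union of $p+1$ mutually unbiased bases is a $2$-design \cite{KR}. So is a set of $p^2$ unit vectors with $|\langle\varphi,\psi\rangle|^2=1/(p+1)$ for $\varphi\ne\psi$ \cite{RBSC}. Both are $1$-coherent.

\subsection{Polynomial phases}

Fix $r\ge2$ and let $p>r$ be prime. Let $\Dic$ consist of the signals $x\mapsto p^{-1/2}e^{2\pi if(x)/p}$, where $f\in\mathbb F_p[x]$ has degree at most $r$ and $f(0)=0$. Adjoin the standard basis to obtain $\Dic^+$. By Weil's bound, $\Dic^+$ is $(r-1)$-coherent. An unordered pair in $\mathbb F_p$ is determined by its sum and its sum of squares. Hence the average of $(\psi^*M\psi)(\psi^*M'\psi)$ over $\Dic$ is
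\[
p^{-2}\Big(\Tr M\,\Tr M'+\Tr MM'-\sum_xM_{xx}M'_{xx}\Big).
\]
Giving total weight $p/(p+1)$ to $\Dic$ and $1/(p+1)$ to the standard basis yields (\ref{design}).

\appendix

\section{Proofs of the auxiliary statements}\label{proofs_sec}

\subsection{Proof of Proposition \ref{local_prop}}

We use only (\ref{variance}), (\ref{initial}) and the deterministic facts of \ref{deriv_sub}. Denote the given time and parameter by $t_*$ and $L_*$. We may assume that $\sigma_*=L_*-t_*$ exceeds a large constant. Consider all pairs $(t,L)$ with $t\le t_*$ and $L\in\{L_*,L_*+1,\dots\}$, $L\le5n$. Put $F_t=m_t(z_{t,L})-d_L$, so that $F_0=0$.

Let $m,m'$ and $D,D'$ be the values and derivatives of $m_t$ and $D_t(a,\cdot)$ at $z_{t+1,L}$. By (\ref{rankone}), with $a=a_{t+1}$,
\[
F_{t+1}-F_t=m-m_t(z_{t,L})-\frac{D'}{nD}.
\]
By (\ref{ward}), $|D'|\le\im D/\im z_{t+1,L}$. So $|D'/(nD)|\le C/\sigma$ always holds. By Azuma's inequality, the martingale part of $F_t$ exceeds $\sigma^{-9/20}$ in modulus with probability at most $4\exp(-c\sigma^{1/10})$. At most $j+1$ pairs have $\sigma=\sigma_*+j$. Hence, outside an event of probability $C\exp(-c\sigma_*^{1/10})$, the martingale part is at most $\sigma^{-9/20}$ for all pairs.

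Outside that event we prove, by induction on $t$, that $|F_t|\le\sigma^{-2/5}$ for all $L$. Assume this up to time $t$. One of the numbers $L\pm\lceil\sigma^{4/5}\rceil$ belongs to our family, so (\ref{deriv2}) gives $|m'|\le C+Cn\sigma^{-6/5}$. By (\ref{variance}), $\Ex_a|D-m|^2\le C/\sigma$. Therefore
\[
\Ex_a\frac{D'}{nD}=\frac{m'}{nm}+\Ex_a\Big[\frac{D'}{nD}\cdot\frac{m-D}m\Big]=\frac{m'}{nm}+O(\sigma^{-3/2}).
\]
Also $m-m_t(z_{t,L})=m'/(nd_L)+O(\sigma^{-2})$, and $|m-d_L|\le|F_t|+C/\sigma$. Thus
\[
\big|\Ex[F_{t+1}-F_t\mid\mathcal F_t]\big|\le\frac{C|m'|}n|m-d_L|+C\sigma^{-3/2}\le\frac Cn|F_t|+C\sigma^{-3/2}.
\]
The same bound holds at all earlier times. Gronwall's inequality gives $|F_{t+1}|\le C(\sigma-1)^{-9/20}$. This is less than $(\sigma-1)^{-2/5}$ because $\sigma_*$ is large, and the induction is complete.

\subsection{Proof of Proposition \ref{regular_prop}}

By Proposition \ref{local_prop}, (R1) holds at all times outside an event of probability $\exp(-n^c)$.

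Fix $L$ and atoms $u,v$, possibly equal. Apply Lemma \ref{step_lemma} to $(x,y)=(u,v)$, removing $u,v$ from $U$. Set $\delta_j=0$ from the first time at which (R1) or (R2) fails, an atom is repeated, or one of $u,v$ is used. Before that time $B\le C$ and $|\delta_j|\le C(L-j)^{-2/3}$.

Let $\sigma=L-t\ge b$. In the sum $\sum_{j<t}\delta_j(a_{j+1})$, the conditional means add up to $O(\sigma^{-2/5})$ and the conditional variances add up to $O(\sigma^{-1})$. Freedman's inequality \cite{Fr} states that a real martingale starting at zero, with increments at most $\epsilon$ in modulus and total conditional variance at most $V$, exceeds $\tau$ with probability at most $\exp(-\tau^2/(2V+2\epsilon\tau))$. So the sum is $O(\sigma^{-2/5})$ outside an event of probability $4\exp(-c\sigma^{1/5})$.

By (\ref{weights}), there are at most $n^C$ choices of $u,v,t,L$. Hence this bound holds for all of them outside an event of probability $\exp(-n^c)$. Since $C\sigma^{-2/5}+Cn^{-1/2}\le\sigma^{-1/3}$, induction on time, starting from (\ref{initial}), shows that (R2) holds as long as the atoms are distinct.

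It remains to prove (R3). By (\ref{rankone}),
\[
D_t(a_t,z)=2\theta^{-1}-\theta^{-2}/D_{t-1}(a_t,z).
\]
If $a_t$ is unused at time $t-1$ and (R2) holds then, we have $D_{t-1}(a_t,z_{t+1,L})=d_L+o(1)$. As $|d_L^{-1}|\le2$, this gives (R3) for $j=t$. The atoms $a_1,\dots,a_t$ are exchangeable, so the same probability bound holds for each $j\le t$. A union bound finishes the proof.

\subsection{Proof of Proposition \ref{gauss_prop}}

After an arbitrarily small perturbation, we may assume that $x_1<\dots<x_p$. Let $V$ be the Vandermonde determinant, and put $\chi(z)=\prod_j(z-x_j)$.

\textbf{The kernel.} For a single Gaussian column $\gamma$, the new eigenvalues satisfy $x_1<y_1<x_2<\dots<y_p$ and
\[
\beta^{-1}|\gamma_j|^2=\frac{\prod_i(y_i-x_j)}{\prod_{i\ne j}(x_i-x_j)},\qquad \beta^{-1}\sum_j|\gamma_j|^2=\sum_j(y_j-x_j).
\]
The Jacobian is a Cauchy determinant. It shows that the density of $y$ is the case $K=1$ of
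\[
\frac{V(y)}{V(x)}\det\big[G_K(y_j-x_i)\big],\qquad G_K(u)=\frac{\beta^Ku^{K-1}e^{-\beta u}}{(K-1)!}\one_{u>0}.
\]
The formula for general $K$ follows from unitary invariance and the Andr\'eief identity. Define the polynomials
\[
q_i(z)=(1-\beta^{-1}\partial_z)^K\frac{\chi(z)}{\chi'(x_i)(z-x_i)}.
\]
They satisfy $\int G_K(y-x_j)q_i(y)\,dy=\delta_{ij}$ and $\det[q_i(y_j)]=V(y)/V(x)$. So the eigenvalues form a biorthogonal ensemble, which is determinantal with kernel $\sum_iG_K(u-x_i)q_i(v)$.

Put $\mathcal E(z)=e^{-\beta z}\chi(z)$, so that $\mathcal E'/\mathcal E=-f$. Apply Cauchy's formula and drop the factor $e^{\beta(v-u)}$, which does not affect determinants. The kernel becomes
\[
\mathcal K(u,v)=\frac K{2\pi i}\oint\frac{\mathcal E(z)}{(z-v)^{K+1}}\sum_{x_i<u}\frac{(x_i-u)^{K-1}}{\mathcal E'(x_i)(x_i-z)}\,dz ,
\]
where the contour surrounds $v$.

\textbf{The contours.} Let $u,v$ range over a bounded set, with $u\notin\{x_i\}$. All estimates below are uniform in $u,v$. Put
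\[
\Psi(\xi)=K^{-1}\log|\mathcal E(u+K\xi)|-\log|\xi| .
\]
On $\C_+$ this is the real part of a function with derivative $-f(u+K\xi)-1/\xi$, which tends to $-d-1/\xi$. So $\Psi$ has a critical point $\xi_K\to\xi_*=-1/d\in\C_+$. Adding a constant, assume that $\Psi(\xi_K)=0$. Then
\begin{equation}\label{action}
\Psi(\xi)\longrightarrow\re(\xi/\xi_*)-1-\log|\xi/\xi_*|
\end{equation}
locally uniformly on $\C_+$, with all derivatives.

Let $z=u+K\xi$ run over the circle $|\xi|=|\xi_K|$. Let $w=u+K\omega$ run upward along the contour $\mathcal C$ which is symmetric under conjugation and on which, in $\C_+$, $\omega$ goes straight from $0$ to $B\xi_K$ and then vertically to infinity. Here $B>1$ is a large constant. The two contours cross at $z_+=u+K\xi_K$ and at $\bar z_+$. Closing $\mathcal C$ to the left shows that the sum over $x_i<u$ equals
\[
\frac1{2\pi i}\int_{\mathcal C}\frac{(w-u)^{K-1}\,dw}{\mathcal E(w)(w-z)}-\one_{\{z\text{ left of }\mathcal C\}}\frac{(z-u)^{K-1}}{\mathcal E(z)} .
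\]
The contribution of the second term has an elementary antiderivative, and we obtain
\begin{multline}\label{kernel}
\mathcal K(u,v)=\frac1{\pi(u-v)}\im\Big[\Big(\frac{z_+-u}{z_+-v}\Big)^K\Big]\\
+\frac K{(2\pi i)^2}\oint\int_{\mathcal C}\frac{\mathcal E(z)(w-u)^{K-1}}{\mathcal E(w)(z-v)^{K+1}}\,\frac{dw\,dz}{w-z}.
\end{multline}
The first term tends to
\begin{equation}\label{limit}
e^{(u-v)\re d}\,\frac{\sin((u-v)\im d)}{\pi(u-v)} .
\end{equation}
The second is at most
\begin{equation}\label{double}
C\iint\frac{e^{K(\Psi(\xi)-\Psi(\omega))}}{|\omega|\,|\omega-\xi|}\,|d\xi|\,|d\omega| .
\end{equation}

\textbf{The double integral.} The function $\Psi$ is symmetric under conjugation, so we estimate it in $\C_+$. On the circle through $\xi_*$, the limit in (\ref{action}) has a strict nondegenerate maximum at $\xi_*$. On the ray through $\xi_*$, it has a strict nondegenerate minimum there. Hence
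\[
\Psi(\xi)\le-c|\xi-\xi_K|^2,\qquad \Psi(\omega)\ge c|\omega-\xi_K|^2
\]
on the parts of the circle and of the segment which lie in a fixed compact subset of $\C_+$. Three pieces remain. Let $\epsilon$ be a small constant.

\begin{itemize}
\item Suppose $\xi$ is on the circle and $\im\xi\le\epsilon$. Since $|\mathcal E|$ increases along vertical lines, $\Psi(\xi)\le\Psi(\xi+i\epsilon)+C\epsilon\le-c$.
\item Suppose $\omega=\tau\xi_K$ with $\tau\le\epsilon$. The Schwarz--Pick lemma for $f:\C_+\to\C_+$ gives $|f(u+K\omega)|\le C(\epsilon/\tau)|f(u+K\epsilon\xi_K)|$. So $|\omega f(u+K\omega)|\le1/2$ and $\tau\,d\Psi/d\tau\le-1/2$. Thus $\Psi(\omega)\ge c+\frac12\log(\epsilon/\tau)$.
\item Suppose $\omega$ is on the vertical part, and put $y=\im\omega$. The quantity $y\im f(u+K\omega)$ increases with $y$, and it exceeds $2$ at $\omega=B\xi_K$ if $B$ is large. So $d\Psi/dy=\im f(u+K\omega)-y/|\omega|^2\ge1/y$. Thus $\Psi(\omega)\ge c+\log\big(y/\im(B\xi_K)\big)$.
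\end{itemize}

The integrand in (\ref{double}) is therefore at most $C\min(1,|\omega|^{-2})/|\omega-\xi|$, which is integrable because the contours cross at right angles. It tends to zero away from the crossings. Hence (\ref{double}) tends to zero, and $\mathcal K$ converges locally uniformly to (\ref{limit}). This is a kernel for the sine process of density $\pi^{-1}\im d$. By Hadamard's inequality, the Fredholm series for the Laplace functionals converge, which proves the proposition.

\end{document}
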